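\documentclass[a4paper,leqno]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\newcommand{\bn}{\mathbb N}
\newcommand{\bz}{\mathbb Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fc}{\mathfrak c}
\newcommand{\co}{\mathrm{c}_0}
\newcommand{\coo}{\mathrm{c}_{00}}
\newcommand{\vare}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Bignorm}[1]{\Big\lVert #1\Big\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{thm}{Theorem}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[thm]{Lemma}
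\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Closed ideals and the diagonal-plus-compact property]{Closed
  ideals of operators on a sequence space with the
  diagonal-plus-compact property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{47L20, 46B03, 46B15, 46B28}

\begin{abstract}
  We construct a uniformly convex Banach space $X$ with an
  unconditional basis on which every operator is the sum of a diagonal
  operator and a compact operator. By work of Gowers and Maurey, a
  space with an unconditional basis was known to exist in which this
  holds with ``strictly singular'' in place of ``compact''. The Calkin
  algebra of $X$ is $\ell_\infty/\co$, and we determine all $2^{\fc}$
  closed ideals of $\cL(X)$: the non-zero ones correspond to the
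  ideals of the Boolean algebra of subsets of $\bn$ modulo finite
  sets. The construction rests on a norm in which averaging any block
  sequence, of vectors or of functionals, translates its distribution
  of weights.
\end{abstract}

\maketitle

\section{Introduction}

Calkin's theorem of 1941~\cite{calkin} and its extension by Gohberg,
Markus and Fel'dman~\cite{gmf} say that $\cL(X)$ has just one closed
ideal besides $\{0\}$ and $\cL(X)$ when $X$ is $\co$ or $\ell_p$,
$1\leq p<\infty$. Among infinite-dimensional separable spaces with an
unconditional basis, we know of only two further published cases in
which all closed ideals have been found. These are
$\big(\bigoplus\ell_2^n\big)_{\co}$ and its dual, with four closed
ideals each~\cite{llr,lsz}. Most of the later work gives lower bounds
instead. Schlumprecht and Zs\'ak~\cite{sz} found continuum many closed
ideals in $\cL(\ell_p\oplus\ell_q)$, $1<p<q<\infty$. Freeman,
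Schlumprecht and Zs\'ak~\cite{fsz17} then used diagonal operators to
embed the Boolean algebra $\fB$ of subsets of $\bn$ modulo finite sets
into the lattice of closed ideals of $\cL(\ell_p,\co)$, $1<p<\infty$.
Their embedding preserves joins, and they asked whether it preserves
meets. The largest possible number $2^{\fc}$ of closed ideals was
reached for $L_p$, $1<p\neq 2<\infty$, by Johnson and
Schechtman~\cite{js}, and for $\ell_p\oplus\ell_q$ in~\cite{fsz21}.
None of these results describes the whole lattice.

On a space with an unconditional basis, every bounded scalar sequence
defines a diagonal operator. Each element $[A]$ of $\fB$ therefore
gives a closed ideal, generated by the compact operators and the basis
projection $P_A$. Such ideals were studied by Beanland, Kania and
Laustsen~\cite{bkl}. The question behind this paper is whether these
unavoidable operators and ideals can account for everything. Is there
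a space with an unconditional basis that has the
\emph{diagonal-plus-compact property}, meaning that every operator on
it is a compact perturbation of a diagonal one?

The closest earlier result is due to Gowers and Maurey~\cite{gm97}.
They proved that on Gowers' space~\cite{gowers} every operator is a
\emph{strictly singular} perturbation of a diagonal operator. Related
spaces appear in~\cite{abr,aa}, and Mankiewicz~\cite{mank} had earlier
found a superreflexive space whose algebra of operators maps
homomorphically onto $\ell_\infty$. Such theorems leave the small
ideals undetermined, and spaces of this kind tend to carry non-compact
strictly singular operators; see~\cite{as}. For scalar operators, the
passage from strictly singular to compact perturbations was made by
Argyros and Haydon~\cite{ah} by means of Bourgain--Delbaen
$\mathcal L_\infty$-spaces. That method has since produced many Calkin
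algebras, among them $C(K)$ for every compact metric space
$K$~\cite{motakis}; see also~\cite{mpb,ls}. It cannot produce the space
asked for here, which has to be reflexive (see
Section~\ref{sec:remarks}). Our main result answers the question.

\begin{mainthm}
  \label{mainthm:space}
  Let $1<p<\infty$ and $0<\vare<p-1$. There is an
  infinite-dimensional, uniformly convex Banach space $X$ with a
  normalized $1$-unconditional basis such that every operator on $X$
  is the sum of a diagonal operator and a compact operator. Moreover,
  $X$ is $(p-\vare)$-convex and $(p+\vare)$-concave with
  constants~$1$.
\end{mainthm}

For this space the Boolean algebra used in~\cite{fsz17} describes the
entire ideal structure.

\begin{mainthm}
  \label{mainthm:ideals}
  The map $\cJ\mapsto\{[A]:\,P_A\in\cJ\}$ is an isomorphism from the
  lattice of non-zero closed ideals of $\cL(X)$ onto the lattice of
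  all ideals of $\fB$. In particular, $\cL(X)$ has exactly $2^{\fc}$
  closed ideals, and each is generated by the basis projections it
  contains.
\end{mainthm}

The proof applies equally to direct sums of finite-dimensional spaces
formed with the space $X$ that we construct. This yields a family of
non-separable Calkin algebras.

\begin{mainthm}
  \label{mainthm:calkin}
  Let $(F_n)$ be a sequence of finite-dimensional Banach spaces and
  $U=\big(\bigoplus F_n\big)_X$. Then $\cL(U)/\cK(U)$ is isometrically
  isomorphic, as a Banach algebra, to
  \[
  \Big(\bigoplus\cL(F_n)\Big)_{\ell_\infty}\Big/
  \Big(\bigoplus\cL(F_n)\Big)_{\co}\ .
  \]
  In particular, the $C^*$-algebras $\ell_\infty/\co$ and
  $\prod M_n/\bigoplus M_n$ are Calkin algebras of uniformly convex
  spaces with unconditional bases.
\end{mainthm}

Several ingredients of the construction are borrowed. The
normalization of $n$ successive pieces by $n^{-1/2}$ is that of
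Tzafriri's space~\cite{tz}. Constraints on the pieces in an implicit
norm were introduced by Odell and Schlumprecht~\cite{os} and developed
by Argyros and Motakis~\cite{am}, whose work also features an upper
estimate valid for all block sequences. Combining a sequence of
seminorms by an $\ell_q$-sum is another known device, used for example
by Edgington~\cite{edg}. Our special sequences are a form of the
Maurey--Rosenthal coding~\cite{mr}, applied to disjoint supports as
in~\cite{gowers}. Interpolation as a way of making such a space
uniformly convex goes back to Ferenczi~\cite{fer}. The new point is a
pair of matching estimates, Lemmas~\ref{lem:vectors}
and~\ref{lem:functionals}. They turn an \emph{arbitrary} block sequence
of vectors and an \emph{arbitrary} block sequence of functionals into
averages with prescribed weights, using the same coefficients and
losing only an absolute constant. This is what gives compactness
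rather than strict singularity.

Section~\ref{sec:norm} contains the construction of an auxiliary norm
and the estimates for it. In Section~\ref{sec:ideals} we define $X$ and
prove the three theorems above. Section~\ref{sec:remarks} treats
subspaces and quotients of $X$ and lists some questions.

Scalars may be real or complex. Operators are bounded and linear,
$\cL(U,W)$ and $\cK(U,W)$ are the spaces of all operators and of compact
operators from $U$ to $W$, and $\ip{x}{f}$ is the value of the
functional $f$ at the vector $x$. The index conjugate to $p$ is denoted
by $p'$.

\section{A norm in which averaging translates weights}
\label{sec:norm}

We let $\coo$, the space of finitely supported scalar sequences, act on
itself by $\ip{x}{f}=\sum_i x(i)f(i)$. An \emph{interval} is a non-empty
finite interval of $\bn$. We write $E<F$ if $\max E<\min F$, and $Ex$
for the restriction of $x$ to $E$. A \emph{block sequence} is a sequence
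of vectors, possibly zero, supported in intervals $I_1<I_2<\dots$. A
\emph{probability vector} is a non-negative element of $\coo$ whose
coordinates sum to~$1$.

A seminorm $\rho$ on $\coo$ is \emph{solid} if $\abs{x}\leq\abs{y}$
implies $\rho(x)\leq\rho(y)$. We say that $f\in\coo$ is
\emph{dominated} by $\rho$ if $\abs{\ip{x}{f}}\leq\rho(x)$ for all $x$.
When $\rho$ is solid, every $g$ with $\abs{g}\leq\abs{f}$ is then
dominated by $\rho$ as well.

Let $\norm{\cdot}$ be a solid norm on $\coo$ with dual norm
$\norm{\cdot}_*$. Two sequences $(x_n)$ and $(f_n)$ of non-negative
vectors form a \emph{split pair} if $\norm{x_n}\leq1$ and
$\norm{f_n}_*\leq1$ for all $n$, and there are intervals $I_1<I_2<\dots$
such that $x_n$ and $f_n$ are supported on disjoint subsets of $I_n$.
This section is devoted to the following result.

\begin{thm}
  \label{thm:key}
  There is a solid norm on $\coo$ with
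  $\norm{x}_{\ell_\infty}\leq\norm{x}\leq\norm{x}_{\ell_1}$ such that
  for every split pair $(x_n)$, $(f_n)$ there is a probability vector
  $(t_n)$ with
  \[
  \Bignorm{\sum_n\sqrt{t_n}\,x_n}\leq2^{10}\qquad\text{and}\qquad
  \Bignorm{\sum_n\sqrt{t_n}\,f_n}_*\leq2^{-11}\ .
  \]
\end{thm}

All that matters about the two constants is that their product is less
than~$1$.

We first define the norm. Fix $M=4^{15}$, and put
\[
\kappa=\Big(\sum_{j=1}^\infty2^{-4j}\Big)^{1/4}=15^{-1/4}<0.51\ .
\]
Let $\cQ$ be the set of non-negative vectors in $\coo$ with rational
coordinates. A \emph{node} is a sequence $s=(h_1,\dots,h_k)$ of
disjointly supported elements of $\cQ$ with $0\leq k<M$. There are
countably many nodes. We can therefore choose pairwise disjoint sets
$L(s)\subset\bn$, one for each node $s$, such that $L(s)$ contains
arbitrarily long intervals and $\min L(s)$ exceeds every element of the
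support of every term of~$s$.

A \emph{system} is a sequence $\nu_1\geq\nu_2\geq\dots$ of solid norms on
$\coo$ that lie between the $\ell_\infty$-norm and the $\ell_1$-norm.
Given a system, we define for $d,j\in\bn$ and $L\subset\bn$
\begin{gather*}
  V_d(x)=\sup\Big\{\sum_{l=1}^{m}\nu_{\min E_l}(E_lx):\,
  m\leq d,\ E_1<\dots<E_m\text{ intervals}\Big\}\ ,\\
  \rho_j(x)=2^{-j}\,V_{4^j}(x)\ ,\qquad
  \rho_L(x)=\Big(\sum_{j\in L}\rho_j(x)^4\Big)^{1/4}\ ,\qquad
  \rho=\rho_{\bn}\ .
\end{gather*}
We refer to $j$ as a \emph{weight}. A sequence $(h_1,\dots,h_k)$ of
disjointly supported elements of $\cQ$ with $k\leq M$ is \emph{special}
if each $h_l$ is dominated by $\rho_{L(s_l)}$, where
$s_l=(h_1,\dots,h_{l-1})$. For $r\in\bn$ we set
\[
\sigma_r(x)=\sup\sum_{l:\ \min L(s_l)\geq r}\ip{\abs{x}}{h_l}\ ,
\]
the supremum being over all special sequences. Finally, we let
$\nu_r'(x)$ be the largest of the three numbers
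$\norm{x}_{\ell_\infty}$, $\rho_{[r,\infty)}(x)$ and $\sigma_r(x)$.

Since $V_d(x)\leq\norm{x}_{\ell_1}$, we have
$\rho(x)\leq\kappa\norm{x}_{\ell_1}$. The terms of a special sequence
thus have coordinates at most $\kappa$, and they are disjointly
supported, so $\sigma_r(x)\leq\norm{x}_{\ell_1}$. Hence $\nu'=(\nu'_r)$
is again a system. The map $\nu\mapsto\nu'$ preserves the pointwise
order, because enlarging $\nu$ enlarges each $\rho_j$ and with it the
collection of special sequences. The Knaster--Tarski argument now gives
a fixed point. Indeed, let $\nu$ be the pointwise supremum of all
systems $\mu$ with $\mu\leq\mu'$; the constant sequence of
$\ell_\infty$-norms is one of them. Then $\nu\leq\nu'$, so
$\nu'\leq\nu''$, and therefore $\nu'\leq\nu$.

We fix this system from now on. Thus
\begin{equation}
  \label{eq:implicit}
  \nu_r(x)=\max\big\{\norm{x}_{\ell_\infty},\ \rho_{[r,\infty)}(x),\
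  \sigma_r(x)\big\}\qquad(r\in\bn,\ x\in\coo)\ .
\end{equation}
The norm in Theorem~\ref{thm:key} is $\norm{x}=\nu_1(x)$.

Here is an informal account of why this norm works. Regard
$(\rho_j(x))_j\in\ell_4$ as the distribution of weights of $x$. Along a
subsequence of a bounded block sequence, this distribution splits into
a convergent part and a part that escapes to infinity. In the
definition of $V_d$, a piece lying far to the right is measured by
large weights only. As a result, when we add $4^k$ widely separated
terms and divide by $2^k$, the convergent part is translated by $k$,
while the escaping part reappears near the weight $k$. The same happens
to functionals. Choosing $k$ in the middle of a long interval of $L(s)$,
we can therefore approximate $M$ averages of the $f_n$ by a multiple of
a special sequence, so that their sum is bounded. This special sequence
does not meet the corresponding averages of the $x_n$, whose sum then
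has norm of order $\sqrt M$ rather than~$M$.

The first lemma allows us to localize the norm to an interval $I$.
Define $V_d^I$, $\rho_j^I$ and $\rho^I$ in the same way as $V_d$,
$\rho_j$ and $\rho$, but using only intervals $E_l\subset I$.

\begin{lem}
  \label{lem:local}
  Let $x\in\coo$.
  \begin{enumerate}
  \item[(i)]
    If $\supp x\subset[r,\infty)$, then $\norm{x}\leq\rho(x)+\nu_r(x)$.
  \item[(ii)]
    For every interval $I$ we have $\norm{Ix}\leq7\rho^I(x)$.
  \end{enumerate}
\end{lem}

\begin{proof}
  In a special sequence, let $h_l$ be the first term whose support
  meets $\supp x$. Then $\ip{\abs{x}}{h_l}\leq\rho(x)$, and
  $\min L(s_m)>r$ for all $m>l$. Hence
  $\sigma_1(x)\leq\rho(x)+\sigma_r(x)$, and (i) follows
  from~\eqref{eq:implicit}.

  For (ii), let $r=\min I$. In computing $V_d(Ix)$ we need only use
  intervals that meet $I$. At most one of them starts to the left of
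  $r$, and it contributes at most $\norm{Ix}$. The others can be
  intersected with $I$ without changing their minima. Thus
  $\rho_j(Ix)\leq2^{-j}\norm{Ix}+\rho^I_j(x)$ for all $j$. We also have
  $\nu_r(Ix)\leq V^I_4(x)\leq2\rho^I(x)$. Now (i) gives
  $\norm{Ix}\leq\kappa\norm{Ix}+3\rho^I(x)$, and $3/(1-\kappa)<7$.
\end{proof}

The next lemma is our only upper estimate. It will be used twice.

\begin{lem}
  \label{lem:upper}
  Let $k,r\in\bn$ and $N=4^k$. Let $x_1,\dots,x_N$ be vectors of norm
  at most~$1$ supported in successive subintervals of $[r,\infty)$, and
  put $u=x_1+\dots+x_N$. Let $b=(b_j)_{j\geq1}$ be non-negative with
  $\norm{b}_{\ell_4}\leq2$. Assume that
  \begin{enumerate}
  \item[(a)]
    $\rho_j(x_i)\leq b_j$ for all $i$ and all $j<r$;
  \item[(b)]
    there are pairwise disjoint sets $L_1,\dots,L_N\subset\bn$ with
    $\rho_{[r,\infty)\setminus L_i}(x_i)\leq1/N$ for all $i$;
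  \item[(c)]
    $\sigma_r(u)\leq2$.
  \end{enumerate}
  For $m\in\bz$ put $c_m=4\cdot2^{-\abs{m}/2}+2b_m$, where $b_m=0$ for
  $m\leq0$. Then
  \begin{gather}
    \label{eq:high}
    \nu_r(u)\leq2N^{1/4}\ ,\\
    \label{eq:low}
    \rho_j(u)\leq2^{-j}\norm{u}+c_{j-k}\sqrt N\qquad
    \text{for all }j<r\ ,\\
    \label{eq:total}
    \norm{u}\leq30\sqrt N\ .
  \end{gather}
\end{lem}

\begin{proof}
  By (b), the sequences $(\rho_j(x_i))_{j\geq r}$, $1\leq i\leq N$, are
  within $1/N$ of disjointly supported elements of the unit ball of
  $\ell_4$. So for non-empty $A\subset\{1,\dots,N\}$ we have
  \[
  \rho_{[r,\infty)}\Big(\sum_{i\in A}x_i\Big)\leq\abs{A}^{1/4}+1
  \leq2\abs{A}^{1/4}\ .
  \]
  For an interval $E$, let $n(E)$ be the number of indices $i$ with
  $Ex_i\neq0$. Using (c), \eqref{eq:implicit} and solidity, we obtain
  \begin{equation}
    \label{eq:piece}
    \nu_r(Eu)\leq2\,n(E)^{1/4}\ .
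  \end{equation}
  This includes~\eqref{eq:high}.

  Now fix $j<r$, and let $d=4^j$. Consider intervals $E_1<\dots<E_m$
  with $m\leq d$ and $n_l=n(E_l)\geq1$ for all $l$. The first
  contributes at most $\norm{u}$ to the sum defining $V_d(u)$. The
  others satisfy $\min E_l>r$, so~\eqref{eq:piece} applies to each term
  of
  \[
  S=\sum_{l=2}^m\nu_{\min E_l}(E_lu)\ .
  \]
  To prove~\eqref{eq:low} we must show that
  $2^{-j}S\leq c_{j-k}\sqrt N$. Since both the intervals and the vectors
  are successive, $\sum_l(n_l-1)\leq N-1$.

  If $j\leq k$, then $\sum_ln_l\leq2N$, and H\"older's inequality gives
  \[
  2^{-j}S\leq d^{-1/2}\cdot2d^{3/4}(2N)^{1/4}
  =2^{5/4}\,2^{(j-k)/2}\sqrt N\leq c_{j-k}\sqrt N\ .
  \]

  Suppose that $j>k$. The terms of $S$ with $n_l\geq2$ add up to at
  most $\sum_l4(n_l-1)\leq4N$. In each remaining term we have
  $E_lu=E_lx_i$ for a single $i$. Let $d_i$ be the number of such terms
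  belonging to $i$, and put $\tau=4^{j-k}=d/N$. Dividing these $d_i$
  terms into groups of size at most $\tau$ and using (a), we bound
  their sum by
  \[
  \lceil d_i/\tau\rceil\,V_\tau(x_i)\leq
  \lceil d_i/\tau\rceil\,2^{j-k}b_{j-k}\ .
  \]
  As $\sum_i\lceil d_i/\tau\rceil\leq d/\tau+N=2N$, it follows that
  \[
  2^{-j}S\leq2^{-j}\big(4N+2N\cdot2^{j-k}b_{j-k}\big)
  =\big(4\cdot2^{k-j}+2b_{j-k}\big)\sqrt N\leq c_{j-k}\sqrt N\ .
  \]
  This proves~\eqref{eq:low}.

  Finally, $\norm{c}_{\ell_4(\bz)}\leq4(5/3)^{1/4}+4<9$. By
  Lemma~\ref{lem:local}(i), \eqref{eq:high} and~\eqref{eq:low},
  \[
  \norm{u}\leq\rho_{[1,r)}(u)+2\nu_r(u)
  \leq\kappa\norm{u}+9\sqrt N+4N^{1/4}\ .
  \]
  Since $13/(1-\kappa)<30$, we get~\eqref{eq:total}.
\end{proof}

We say that a statement about integers $n_1<\dots<n_N$ holds
\emph{asymptotically} if it holds whenever $n_1$ is sufficiently large
and each further $n_i$ is sufficiently large in terms of
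$n_1,\dots,n_{i-1}$. If two statements hold asymptotically, then so does
their conjunction.

\begin{lem}
  \label{lem:vectors}
  Every block sequence of vectors of norm at most $1$ has a subsequence
  $(x_n)$ with the following property. Given $\vare>0$, for all
  sufficiently large $w$ and all $k>w$, it is asymptotically true that
  the vector $y=2^{-k}\sum_{i=1}^{4^k}x_{n_i}$ satisfies
  $\norm{y}\leq30$ and
  \[
  \rho_j(y)\leq30\cdot2^{-j}+\delta_j\qquad
  \text{whenever }\abs{j-k}>w
  \]
  for some non-negative sequence $\delta$ with
  $\norm{\delta}_{\ell_4}\leq\vare$.
\end{lem}

\begin{proof}
  For nodes $s$ and $s'$, write $s\preceq s'$ if $s$ is an initial
  segment of $s'$, equality being allowed. Put
  \[
  \mu_n(s)=\sum_{s'\succeq s}\rho_{L(s')}(x_n)^4\ .
  \]
  The sets $L(s')$ are disjoint, and a node has at most $M$ initial
  segments, so $\sum_s\mu_n(s)\leq M$. Pass to a subsequence for which
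  $\mu(s)=\lim_n\mu_n(s)$ and $\beta_j=\lim_n\rho_j(x_n)$ exist for all
  $s$ and $j$. Then $\sum_s\mu(s)\leq M$ and
  $\norm{\beta}_{\ell_4}\leq1$. Put $b_j=\beta_j+2^{-j}$, and let
  $(c_m)$ be as in Lemma~\ref{lem:upper}. Let $w$ be so large that
  \begin{equation}
    \label{eq:w}
    \Big(\sum_{\abs{m}>w}c_m^4\Big)^{1/4}+2\cdot2^{-w/2}\leq\vare\ .
  \end{equation}
  Fix $k>w$, and set $N=4^k$ and $\eta=(MN)^{-4}$. Only finitely many
  nodes have $\mu(s)\geq\eta$. Hence we can choose $r$ such that
  \[
  \Big(\sum_{j\geq r}\beta_j^4\Big)^{1/4}<\frac1{2N}\ ,\qquad
  \text{and}\qquad
  \mu(s)<\eta\quad\text{whenever }\min L(s)\geq r\ .
  \]
  We claim that the hypotheses of Lemma~\ref{lem:upper} hold
  asymptotically for $x_{n_1},\dots,x_{n_N}$. If $n_1$ is large, then
  these vectors are supported in $[r,\infty)$ and satisfy~(a).

  For (b), put $r_0=r$. Once $r_{i-1}$ has been defined, all large
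  $n_i$ satisfy $\rho_{[r,r_{i-1})}(x_{n_i})<1/(2N)$. Given such an
  $n_i$, choose $r_i>r_{i-1}$ with
  $\rho_{[r_i,\infty)}(x_{n_i})<1/(2N)$. Then (b) holds with
  $L_i=[r_{i-1},r_i)$.

  For (c), suppose that $n_1,\dots,n_{i-1}$ are given. Only finitely
  many nodes $s$ with $\min L(s)\geq r$ satisfy $\mu_{n_{i'}}(s)>\eta$
  for some $i'<i$. If $n_i$ is large, then $\mu_{n_i}(s)<\eta$ for all
  of them. So, asymptotically, for every node $s$ with
  $\min L(s)\geq r$ there is at most one $i$ with $\mu_{n_i}(s)>\eta$.
  Now take a special sequence $(h_l)$ for which
  $J=\{l:\,\min L(s_l)\geq r\}$ is non-empty, and let $s=s_{\min J}$.
  For $l\in J$ we have $s\preceq s_l$, and so
  \[
  \ip{\abs{x_{n_i}}}{h_l}\leq\rho_{L(s_l)}(x_{n_i})
  \leq\mu_{n_i}(s)^{1/4}\ .
  \]
  Thus $\sum_{l\in J}\ip{\abs{x_{n_i}}}{h_l}\leq M\eta^{1/4}=1/N$ for
  all $i$ with at most one exception. For the exceptional index this
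  sum is at most $\sigma_r(x_{n_i})\leq1$. This proves (c) and the
  claim.

  Lemma~\ref{lem:upper} now gives $\norm{y}\leq30$, together with
  $\rho_j(y)\leq30\cdot2^{-j}+c_{j-k}$ for $j<r$ and
  $\rho_{[r,\infty)}(y)\leq2\cdot2^{-k/2}$. By~\eqref{eq:w}, this is the
  desired conclusion.
\end{proof}

\begin{lem}
  \label{lem:functionals}
  Every block sequence of non-negative functionals of norm at most $1$
  has a subsequence $(f_n)$ with the following property. Given
  $\vare>0$, for all sufficiently large $w$ and all $k>w$, it is
  asymptotically true that the functional
  $g=2^{-k}\sum_{i=1}^{4^k}f_{n_i}$ satisfies
  \[
  g\leq14h+e\ ,
  \]
  where $h\in\cQ$ is dominated by $\rho_{[k,k+w]}$,
  $\supp h\subset\supp g$, $e\geq0$ and $\norm{e}_*\leq\vare$.
\end{lem}

\begin{proof}
  Let $f_n$ be supported in $I_n$, where $I_1<I_2<\dots$. By
  Lemma~\ref{lem:local}(ii), $f_n$ is dominated by $7\rho^{I_n}$. Let
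  $G$ be the space of vectors supported in $I_n$. The map
  $x\mapsto(x,x,\dots)$ embeds $(G,\rho^{I_n})$ isometrically into the
  $\ell_4$-sum of the spaces $(G,\rho_j^{I_n})$, $j\in\bn$. Extending
  $f_n$ to this sum by the Hahn--Banach theorem, we find a non-negative
  sequence $\alpha^{(n)}$ with
  $\norm{\alpha^{(n)}}_{\ell_{4/3}}\leq7$ and
  \begin{equation}
    \label{eq:alpha}
    \abs{\ip{x}{f_n}}\leq\sum_j\alpha_j^{(n)}\rho_j^{I_n}(x)
    \qquad(x\in\coo)\ .
  \end{equation}
  Pass to a subsequence for which $\alpha^{(n)}$ converges
  coordinatewise to some $\alpha$. Then
  $\norm{\alpha}_{\ell_{4/3}}\leq7$. Let $w$ be so large that
  $(\alpha_j)_{j>w}$ has $\ell_{4/3}$-norm at most $\vare/3$. Fix $k>w$
  and put $N=4^k$.

  Given $n_1<\dots<n_N$, let $r_1=1$, $r_{i+1}=1+\max I_{n_i}$ and
  $E_i=[r_i,r_{i+1})$, so that $I_{n_i}\subset E_i$. The number $r_i$
  is determined before $n_i$ is chosen. So it is asymptotically true
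  that $\big(\alpha_j^{(n_i)}-\alpha_j\big)_{j<r_i}$ has
  $\ell_{4/3}$-norm at most $\vare/(3N)$ for every $i$. Split the sum
  in~\eqref{eq:alpha} at $j=r_i$, and note that
  $\rho_j^{I_{n_i}}(x)\leq\rho_j(E_ix)$. H\"older's inequality
  and~\eqref{eq:implicit} give
  \[
  \abs{\ip{x}{f_{n_i}}}\leq\sum_j\alpha_j\rho_j^{I_{n_i}}(x)
  +\frac{\vare}{3N}\norm{x}+7\nu_{r_i}(E_ix)\ .
  \]
  By concatenating families of intervals, we see that
  \[
  \sum_{i=1}^N\rho_j^{I_{n_i}}(x)\leq2^{-j}V_{4^jN}(x)
  =2^k\rho_{j+k}(x)\ .
  \]
  Since $r_i=\min E_i$, we also have
  $\sum_i\nu_{r_i}(E_ix)\leq V_N(x)=2^k\rho_k(x)$. Therefore
  \[
  \abs{\ip{x}{g}}\leq\sum_j\alpha_j\rho_{j+k}(x)
  +\frac\vare3\norm{x}+7\rho_k(x)
  \leq14\rho_{[k,k+w]}(x)+\frac{2\vare}3\norm{x}\ .
  \]
  Apply the Hahn--Banach theorem to the vectors supported in $\supp g$.
  This gives $g=14g'+g''$, where $g'$ and $g''$ are supported in
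  $\supp g$, $g'$ is dominated by $\rho_{[k,k+w]}$, and
  $\norm{g''}_*\leq2\vare/3$. Choose $h\in\cQ$ with $h\leq\abs{g'}$ and
  $14\norm{\abs{g'}-h}_*\leq\vare/3$, and put
  $e=\abs{g''}+14(\abs{g'}-h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
  The conclusions of Lemmas~\ref{lem:vectors}
  and~\ref{lem:functionals} are inherited by subsequences. We may
  therefore assume that they hold for $(x_n)$ and $(f_n)$,
  respectively. Let $\vare=1/(2M^2)$, fix a $w$ that is large enough
  for both lemmas, and choose $r$ with $2^{1-r}\leq\vare$.

  We construct a special sequence $(h_1,\dots,h_M)$ and finite sets
  $A_1<\dots<A_M$ by induction. At step $i$, put
  $L_i=L(h_1,\dots,h_{i-1})$. This set contains arbitrarily long
  intervals, so there is a $k_i$ with
  \[
  W_i=[k_i-w,k_i+w]\subset L_i\cap[r,\infty)\ .
  \]
  Choose a set $A_i$ of $4^{k_i}$ indices, beyond all those used so far
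  and beyond $r$, for which both lemmas apply. Put
  \[
  y_i=\frac{2^{-k_i}}{30}\sum_{n\in A_i}x_n\qquad\text{and}\qquad
  g_i=2^{-k_i}\sum_{n\in A_i}f_n\ .
  \]
  Then $y_i$ is supported in $[r,\infty)$, $\norm{y_i}\leq1$, and
  \begin{equation}
    \label{eq:window}
    \rho_j(y_i)\leq2^{-j}+\delta^{(i)}_j\quad\text{for }j\notin W_i\ ,
    \qquad\text{where }\norm{\delta^{(i)}}_{\ell_4}\leq\vare\ .
  \end{equation}
  Moreover, $g_i\leq14h_i+e_i$, where $\norm{e_i}_*\leq\vare$, and
  $h_i\in\cQ$ is supported in $\supp g_i$ and dominated by
  $\rho_{L_i}$. This completes step~$i$.

  Since $(h_1,\dots,h_M)$ is special, its sum is dominated by
  $\sigma_1$, and hence
  \begin{equation}
    \label{eq:sum-g}
    \norm{g_1+\dots+g_M}_*\leq14+M\vare\leq15\ .
  \end{equation}

  We next apply Lemma~\ref{lem:upper} to $y_1,\dots,y_M$, with $N=M$.
  By~\eqref{eq:window}, condition~(a) holds with
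  $b_j=2^{-j}+\sum_i\delta^{(i)}_j$, and
  $\norm{b}_{\ell_4}\leq\kappa+M\vare\leq2$. Condition~(b) holds because
  \begin{equation}
    \label{eq:off}
    \rho_{[r,\infty)\setminus L_i}(y_i)\leq2^{1-r}+\vare\leq M^{-2}\ .
  \end{equation}
  To check (c), let $(h'_l)$ be any special sequence, and put
  $s'_l=(h'_1,\dots,h'_{l-1})$. We have to add up the numbers
  $\ip{y_i}{h'_l}$ over the at most $M^2$ pairs $(i,l)$ with
  $\min L(s'_l)\geq r$.

  If $s'_l\neq(h_1,\dots,h_{i-1})$, then $L(s'_l)$ is disjoint from
  $L_i$, and $\ip{y_i}{h'_l}\leq M^{-2}$ by~\eqref{eq:off}. These pairs
  contribute at most~$1$ in total. For every other pair we have $l=i$,
  and the two special sequences agree before the $i^{\text{th}}$ place.
  If also $h'_i=h_i$, then $\ip{y_i}{h'_i}=0$, since $(x_n)$, $(f_n)$ is
  a split pair. Otherwise $i$ is the first place at which the two
  sequences differ. This leaves at most one pair, which contributes at
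  most $\rho(y_i)\leq1$. Thus (c) holds, and so
  \begin{equation}
    \label{eq:sum-y}
    \norm{y_1+\dots+y_M}\leq30\sqrt M\ .
  \end{equation}

  Let $t_n=1/(M\abs{A_i})$ for $n\in A_i$, and $t_n=0$ if $n$ lies in
  no $A_i$. By~\eqref{eq:sum-y} and~\eqref{eq:sum-g},
  \[
  \Bignorm{\sum_n\sqrt{t_n}\,x_n}\leq900\leq2^{10}\quad\text{and}\quad
  \Bignorm{\sum_n\sqrt{t_n}\,f_n}_*\leq\frac{15}{\sqrt M}
  \leq2^{-11}\ .\qedhere
  \]
\end{proof}

\section{The space $X$ and the closed ideals of $\cL(X)$}
\label{sec:ideals}

Let $Z$ denote $\coo$ with the norm of Theorem~\ref{thm:key}. Fix
$1<p<\infty$ and $0<\theta<2\min\{1/p,1/p'\}$. There is a unique
$q\in(1,\infty)$ such that
\begin{equation}
  \label{eq:exponents}
  \frac1p=\frac\theta2+\frac{1-\theta}q\ ,\qquad
  \frac1{p'}=\frac\theta2+\frac{1-\theta}{q'}\ .
\end{equation}
We define $X$ to be the Calder\'on product
$Z^\theta\ell_q^{1-\theta}$~\cite{calderon}. This is the completion of
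$\coo$ in the solid norm whose unit ball consists of all $x$ such that
\[
\abs{x}\leq z^\theta u^{1-\theta}\quad\text{for some }z,u\geq0
\text{ with }\norm{z}_Z\leq1,\ \norm{u}_{\ell_q}\leq1\ .
\]
The unit vectors form a normalized $1$-unconditional basis of $X$. We
need Lozanovskii's duality theorem~\cite{loz}, in finite dimensions
only. It says that $f\in\coo$ has $\norm{f}_{X^*}\leq1$ if and only if
\[
\abs{f}\leq g^\theta v^{1-\theta}\quad\text{for some }g,v\geq0
\text{ with }\norm{g}_{Z^*}\leq1,\ \norm{v}_{\ell_{q'}}\leq1\ .
\]
By solidity, $z$ and $u$ can be taken to be supported in $\supp x$, and
$g$ and $v$ in $\supp f$.

Define $1<a<p<b<\infty$ by $1/a=1/p+\theta/2$ and $1/b=1/p-\theta/2$. We
have $\theta a+(1-\theta)a/q=1$, so $(z^\theta u^{1-\theta})^a$ is a
weighted geometric mean of $z$ and $u^q$. Such means are concave, and
hence the set $\{\abs{x}^a:\,x\in\coo,\ \norm{x}_X\leq1\}$ is convex.
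In other words, $X$ is $a$-convex with constant~$1$. In the same way the
dual norm is $b'$-convex, and so $X$ is $b$-concave with constant~$1$.
For small $\theta$, this gives the last assertion of
Theorem~\ref{mainthm:space}; see~\cite[Section~1.d]{lt}.

A real Banach lattice that is $a$-convex and $b$-concave with
constants~$1$ for some $1<a\leq b<\infty$ is uniformly
convex~\cite[Theorem~1.f.1]{lt}. By a theorem of Day~\cite{day}, a sum
of Hilbert spaces formed with a uniformly convex sequence lattice is
again uniformly convex. It follows that, over either field, $X$ and all
the spaces $\big(\bigoplus\ell_2^{k_n}\big)_X$ are uniformly convex. In
particular, $X$ is reflexive, and $\coo$ is dense in $X^*$.

We now transfer Theorem~\ref{thm:key} to $X$ and iterate it.

\begin{prop}
  \label{prop:small}
  Let $(x_n)\subset X$ and $(f_n)\subset X^*$ be bounded sequences of
  non-negative vectors that tend to zero coordinatewise. Assume that
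  $x_n$ and $f_n$ are disjointly supported for each $n$. Then for every
  $\vare>0$ there is a probability vector $(t_n)$ such that
  \[
  \Bignorm{\sum_nt_n^{1/p}x_n}_X\cdot
  \Bignorm{\sum_nt_n^{1/p'}f_n}_{X^*}<\vare\ .
  \]
\end{prop}

\begin{proof}
  We first show that for every $m\in\bn$ and every split pair for the
  norm of $X$ there is a probability vector $(t_n)$ with
  \begin{equation}
    \label{eq:iterate}
    \Bignorm{\sum_nt_n^{1/p}x_n}_X\leq2^{10\theta m}\qquad\text{and}
    \qquad\Bignorm{\sum_nt_n^{1/p'}f_n}_{X^*}\leq2^{-11\theta m}\ .
  \end{equation}
  Write $x_n\leq z_n^\theta u_n^{1-\theta}$ and
  $f_n\leq g_n^\theta v_n^{1-\theta}$ as above. Then $(z_n)$, $(g_n)$ is
  a split pair for $Z$. Let $(t_n)$ be given by Theorem~\ref{thm:key}.
  By~\eqref{eq:exponents} and the disjointness of the supports,
  \begin{align*}
    \sum_nt_n^{1/p}x_n&\leq\Big(\sum_n\sqrt{t_n}\,z_n\Big)^\theta
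    \Big(\sum_nt_n^{1/q}u_n\Big)^{1-\theta}\ ,\\
    \sum_nt_n^{1/p'}f_n&\leq\Big(\sum_n\sqrt{t_n}\,g_n\Big)^\theta
    \Big(\sum_nt_n^{1/q'}v_n\Big)^{1-\theta}\ .
  \end{align*}
  The last sums in these two lines lie in the unit balls of $\ell_q$
  and $\ell_{q'}$, respectively. This proves~\eqref{eq:iterate} for
  $m=1$.

  Assume that~\eqref{eq:iterate} is known for $m$. Applying it to tails
  of the given pair, we get probability vectors $t^{(1)},t^{(2)},\dots$
  with successive supports that all satisfy~\eqref{eq:iterate}. The
  sequences
  \[
  \Big(2^{-10\theta m}\sum_n\big(t_n^{(i)}\big)^{1/p}x_n\Big)_i\ ,\qquad
  \Big(2^{11\theta m}\sum_n\big(t_n^{(i)}\big)^{1/p'}f_n\Big)_i
  \]
  form a split pair. The case $m=1$ provides a probability vector
  $(\tau_i)$ for this pair, and then $t=\sum_i\tau_it^{(i)}$
  satisfies~\eqref{eq:iterate} for $m+1$.

  In the general case we may assume that $x_n$ and $f_n$ have norm at
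  most~$1$. Choose $m$, and then $\eta>0$, such that
  $(2^{10\theta m}+\eta)(2^{-11\theta m}+\eta)<\vare$. After passing to
  a subsequence, there are intervals $I_1<I_2<\dots$ with
  \[
  \sum_n\big(\norm{x_n-I_nx_n}_X+\norm{f_n-I_nf_n}_{X^*}\big)<\eta\ .
  \]
  It remains to apply~\eqref{eq:iterate} to the split pair $(I_nx_n)$,
  $(I_nf_n)$.
\end{proof}

\begin{cor}
  \label{cor:null}
  Let $T\colon U\to W$ be an operator between Banach spaces, let
  $(u_n)$ be weakly null in $U$, and let $(\psi_n)$ be weak$^*$ null in
  $W^*$. Suppose that there are sequences $(x_n)$ and $(f_n)$ as in
  Proposition~\ref{prop:small} such that
  \[
  \Bignorm{\sum_na_nu_n}\leq\Bignorm{\sum_na_nx_n}_X\qquad\text{and}
  \qquad\Bignorm{\sum_na_n\psi_n}\leq\Bignorm{\sum_na_nf_n}_{X^*}
  \]
  for all non-negative $(a_n)\in\coo$. Then $\ip{Tu_n}{\psi_n}\to0$.
\end{cor}

\begin{proof}
  Suppose not. After passing to a subsequence and multiplying $T$ by a
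  scalar, we have $\operatorname{Re}\ip{Tu_n}{\psi_n}\geq2$ for all $n$.
  The numbers $\ip{Tu_m}{\psi_n}$ tend to zero in each index when the
  other is fixed. Passing to a further subsequence, we may thus assume
  that $\sum_{m\neq n}\abs{\ip{Tu_m}{\psi_n}}\leq1$. Every probability
  vector $(t_n)$ then satisfies
  \[
  1\leq\operatorname{Re}\Big\langle T\sum_nt_n^{1/p}u_n,\,
  \sum_nt_n^{1/p'}\psi_n\Big\rangle
  \leq\norm{T}\cdot\Bignorm{\sum_nt_n^{1/p}x_n}_X\cdot
  \Bignorm{\sum_nt_n^{1/p'}f_n}_{X^*}\ .
  \]
  This contradicts Proposition~\ref{prop:small}.
\end{proof}

For Banach spaces $F_n$, the sum $\big(\bigoplus F_n\big)_X$ consists of
all sequences $u=(u(n))$ with $u(n)\in F_n$ and $(\norm{u(n)})_n\in X$,
normed in the obvious way. In any such sum, $P_A$ denotes the projection
onto the coordinates in $A\subset\bn$, and $P_n=P_{\{n\}}$.

\begin{thm}
  \label{thm:diagonal}
  Let $U=\big(\bigoplus F_n\big)_X$ and $W=\big(\bigoplus G_n\big)_X$,
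  where all $F_n$ and $G_n$ are finite-dimensional. Let $T\in\cL(U,W)$,
  and regard $T_n=P_nTP_n$ as an operator from $F_n$ to $G_n$. Then
  $T-\diag(T_n)$ is compact.
\end{thm}

\begin{proof}
  The operator $\diag(T_n)$ has norm $\sup_n\norm{T_n}\leq\norm{T}$.
  Subtracting it, we may assume that $T_n=0$ for all $n$. Suppose that
  the distance from $T$ to $\cK(U,W)$ exceeds some $\delta>0$.

  For every $m$, the operator $T-P_{[m,\infty)}TP_{[m,\infty)}$ has
  finite rank. Hence there are an interval $I\subset[m,\infty)$ and
  elements $u\in U$ and $\psi\in W^*$, both supported in $I$ and of
  norm at most~$1$, such that $\abs{\ip{Tu}{\psi}}>\delta$. As the
  diagonal blocks of $T$ vanish,
  \[
  2^{-\abs{I}}\sum_{A\subset I}\ip{TP_Au}{P_{I\setminus A}^*\psi}
  =\frac14\sum_{i\neq j}\ip{TP_iu}{P_j^*\psi}
  =\frac14\ip{Tu}{\psi}\ .
  \]
  It follows that there are intervals $I_1<I_2<\dots$ and elements
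  $u_n\in U$ and $\psi_n\in W^*$ of norm at most~$1$, supported on
  disjoint subsets of $I_n$, with $\abs{\ip{Tu_n}{\psi_n}}>\delta/4$.

  The finitely supported elements are dense in
  $U^*=\big(\bigoplus F_n^*\big)_{X^*}$ and in $W$. So $(u_n)$ is weakly
  null and $(\psi_n)$ is weak$^*$ null. Corollary~\ref{cor:null} applies
  with $x_n=(\norm{u_n(i)})_i$ and $f_n=(\norm{\psi_n(i)})_i$, and gives
  a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{mainthm:space}
    and~\ref{mainthm:calkin}]
  Theorem~\ref{mainthm:space} follows from Theorem~\ref{thm:diagonal}
  with all $F_n$ and $G_n$ one-dimensional. For
  Theorem~\ref{mainthm:calkin}, consider the homomorphism
  $(T_n)\mapsto\diag(T_n)+\cK(U)$ from
  $\big(\bigoplus\cL(F_n)\big)_{\ell_\infty}$ to $\cL(U)/\cK(U)$. It is
  onto by Theorem~\ref{thm:diagonal}. The distance from $\diag(T_n)$ to
  $\cK(U)$ is at most $\limsup_n\norm{T_n}$, as one sees by removing
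  finitely many blocks. It is at least $\limsup_n\norm{T_n}$ because
  $\norm{P_nKP_n}\to0$ for compact $K$. This gives the required
  isometric isomorphism. For the last assertion, take the $F_n$ to be
  one-dimensional, or take $F_n=\ell_2^n$. In the second case the unit
  vector bases of the $F_n$ together form a $1$-unconditional basis
  of~$U$.
\end{proof}

It takes no extra work to prove Theorem~\ref{mainthm:ideals} in a form
that covers all the spaces $U=\big(\bigoplus\ell_2^{k_n}\big)_X$. Let
$\cR$ be the set of integer sequences $r=(r_n)$ with $0\leq r_n\leq k_n$.
Call $R\subset\cR$ a \emph{rank ideal} if it contains the finitely
supported elements of $\cR$ and every $r\in\cR$ that satisfies
$r\leq r'+r''$ for some $r',r''\in R$. For $r\in\cR$, let $Q_r$ be the
basis projection on $U$ that retains the first $r_n$ coordinates of the
$n^{\text{th}}$ summand for every~$n$.

\begin{thm}
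  \label{thm:rank}
  Let $U=\big(\bigoplus\ell_2^{k_n}\big)_X$. The map
  $\cJ\mapsto R(\cJ)=\{r\in\cR:\,Q_r\in\cJ\}$ is an order isomorphism
  from the set of non-zero closed ideals of $\cL(U)$ onto the set of
  rank ideals. Each closed ideal is generated by the projections $Q_r$
  it contains.
\end{thm}

\begin{proof}
  Let $\cJ$ be a non-zero closed ideal. Since $U$ has a basis, $\cJ$
  contains $\cK(U)$. A bounded operator $\diag(T_n)$ with
  $\rank T_n\leq r_n$ for all $n$ factors through $Q_r$. If
  $r\leq r'+r''$, then $Q_r$ is therefore the sum of an operator
  factoring through $Q_{r'}$ and one factoring through $Q_{r''}$. So
  $R(\cJ)$ is a rank ideal.

  Let $T\in\cL(U)$, and write $T=D+K$ with $D=\diag(T_n)$ and $K$
  compact. For $\vare>0$, let $r(\vare)_n$ be the number of singular
  values of $T_n$ that exceed $\vare$. By the singular value
  decomposition, $Q_{r(\vare)}$ factors through $D$, and $D$ is within
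  $\vare$ of an operator that factors through $Q_{r(\vare)}$. Hence
  \[
  T\in\cJ\quad\Longleftrightarrow\quad
  r(\vare)\in R(\cJ)\text{ for all }\vare>0\ .
  \]
  This proves the last assertion. It also shows that $\cJ\subset\cJ'$
  if and only if $R(\cJ)\subset R(\cJ')$.

  Finally, let $R$ be a rank ideal. By Theorem~\ref{thm:diagonal}, the
  operators $\diag(T_n)+K$ with $(\rank T_n)_n\in R$ and $K$ compact
  form an ideal. Its closure $\cJ$ satisfies $R\subset R(\cJ)$.
  Conversely, if $Q_r\in\cJ$, then $\norm{Q_r-\diag(T_n)-K}<1$ for one
  of these operators. For large $n$, the $n^{\text{th}}$ block of $Q_r$
  is then at distance less than~$1$ from $T_n$. So $T_n$ is injective
  on the range of that block, and $r_n\leq\rank T_n$. Thus $r\in R$, and
  $R(\cJ)=R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm:ideals}]
  Take $k_n=1$ for all $n$. Then $\cR$ is the power set of $\bn$, and
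  the rank ideals are precisely the preimages of the ideals of $\fB$.
  There are at most $2^{\fc}$ of these, and the $2^{\fc}$ free
  ultrafilters on $\bn$ give that many distinct maximal ones.
\end{proof}

\begin{rem}
  Send $[A]\in\fB$ to the closed ideal generated by $P_A$ and $\cK(X)$.
  This is the analogue for $X$ of the embedding in~\cite{fsz17}. By
  Theorem~\ref{mainthm:ideals}, it corresponds to sending an element of
  $\fB$ to the principal ideal it generates. It therefore preserves
  meets as well as joins, and every non-zero closed ideal is a supremum
  of ideals in its range. This does not settle the question about meets
  in $\cL(\ell_p,\co)$ itself.
\end{rem}

\section{Further results, remarks and open problems}
\label{sec:remarks}

Corollary~\ref{cor:null} does not require the operator to be defined on
all of $X$. As a consequence, the scarcity of operators passes to many
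subspaces and quotients. For $A\subset\bn$ we write $X_A=P_A(X)$.

\begin{thm}
  \label{thm:hereditary}
  The space $X$ has the following properties.
  \begin{enumerate}
  \item[(i)]
    The closed linear span of any normalized, disjointly supported
    sequence $(y_k)$ in $X$ has the diagonal-plus-compact property with
    respect to $(y_k)$.
  \item[(ii)]
    If $A$ and $B$ are disjoint subsets of $\bn$, then every operator
    from a closed subspace of $X_A$ to a quotient of $X_B$ is compact.
  \end{enumerate}
\end{thm}

\begin{proof}
  (i) The closed span $Y$ is reflexive, and $(y_k)$ is a
  $1$-unconditional basis of it. Suppose that $T\in\cL(Y)$ has zero
  diagonal and is not compact. As in the proof of
  Theorem~\ref{thm:diagonal}, we find bounded block sequences $(u_n)$
  in $Y$ and $(\psi_n)$ in $Y^*$ with
  $\inf_n\abs{\ip{Tu_n}{\psi_n}}>0$, such that $u_n$ and $\psi_n$ are
  disjointly supported with respect to $(y_k)$. Extend $\psi_n$ to $X$
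  with the same norm. Then delete all coordinates of the extension that
  lie outside the union of the sets $\supp y_k$ with
  $\ip{y_k}{\psi_n}\neq0$. The resulting functional $\tilde\psi_n$ still
  extends $\psi_n$. Corollary~\ref{cor:null}, with $x_n=\abs{u_n}$ and
  $f_n=\abs{\tilde\psi_n}$, gives a contradiction.

  (ii) Let $T\colon U\to W$ be such an operator, and suppose that it is
  not compact. Since $U$ is reflexive, there are a weakly null sequence
  $(u_n)$ in $U$ and a bounded sequence $(\psi_n)$ in $W^*$ such that
  $\ip{Tu_n}{\psi_n}\to1$. Passing to a subsequence and subtracting the
  weak limit, we may assume that $(\psi_n)$ is weakly null. Now $W^*$
  is isometrically a space of functionals on $X$ that are supported
  in~$B$. So Corollary~\ref{cor:null} applies with $x_n=\abs{u_n}$ and
  $f_n=\abs{\psi_n}$, and we again have a contradiction.
\end{proof}

Part~(ii) may be compared with Pitt's theorem. For $p<q$, all operators
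from $\ell_q$ to $\ell_p$ are compact, and the complexity of the ideal
lattice of $\cL(\ell_p\oplus\ell_q)$ comes from the operators in the
other direction. Between $X_A$ and $X_B$, all operators in both
directions are compact.

\begin{rem}
  Reflexivity is forced by the diagonal-plus-compact property. By
  James' theorem, a non-reflexive space with an unconditional basis has
  a complemented subspace isomorphic to $\co$ or to $\ell_1$. Its Calkin
  algebra is then non-commutative.
\end{rem}

We end with two questions that our method does not answer. For $p=2$,
the convexity and concavity exponents of $X$ can be made as close to $2$
as we wish. It is natural to ask how much nearer one can get to the
setting of Calkin's theorem. The following is known to be possible
modulo strictly singular operators~\cite{abr}.

\begin{problem}
  Is there a weak Hilbert space with an unconditional basis and the
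  diagonal-plus-compact property?
\end{problem}

All the lattices described in Theorem~\ref{thm:rank} have cardinality
$2^{\fc}$.

\begin{problem}
  Which countable lattices occur as the lattice of closed ideals of
  $\cL(Y)$ for a Banach space $Y$ with an unconditional basis?
\end{problem}

\begin{thebibliography}{99}

\bibitem{aa}
F.~Albiac and J.~L. Ansorena, \emph{Unconditional structure of Banach
spaces with few operators}, arXiv:2603.07324 (2026).

\bibitem{as}
G.~Androulakis and Th.~Schlumprecht, \emph{Strictly singular,
non-compact operators exist on the space of Gowers and Maurey},
J. London Math. Soc. (2) \textbf{64} (2001), 655--674.

\bibitem{abr}
S.~A. Argyros, K.~Beanland and Th.~Raikoftsalis, \emph{A weak Hilbert
space with few symmetries}, C. R. Math. Acad. Sci. Paris \textbf{348}
(2010), 1293--1296.

\bibitem{ah}
S.~A. Argyros and R.~G. Haydon, \emph{A hereditarily indecomposable
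$\mathcal L_\infty$-space that solves the scalar-plus-compact problem},
Acta Math. \textbf{206} (2011), 1--54.

\bibitem{am}
S.~A. Argyros and P.~Motakis, \emph{A reflexive hereditarily
indecomposable space with the hereditary invariant subspace property},
Proc. London Math. Soc. (3) \textbf{108} (2014), 1381--1416.

\bibitem{bkl}
K.~Beanland, T.~Kania and N.~J. Laustsen, \emph{Closed ideals of
operators on the Tsirelson and Schreier spaces}, J. Funct. Anal.
\textbf{279} (2020), 108668.

\bibitem{calderon}
A.~P. Calder\'on, \emph{Intermediate spaces and interpolation, the
complex method}, Studia Math. \textbf{24} (1964), 113--190.

\bibitem{calkin}
J.~W. Calkin, \emph{Two-sided ideals and congruences in the ring of
bounded operators in Hilbert space}, Ann. of Math. (2) \textbf{42}
(1941), 839--873.

\bibitem{day}
M.~M. Day, \emph{Uniform convexity. III}, Bull. Amer. Math. Soc.
\textbf{49} (1943), 745--750.

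\bibitem{edg}
A.~Edgington, \emph{Some more weak Hilbert spaces}, Studia Math.
\textbf{100} (1991), 1--11.

\bibitem{fer}
V.~Ferenczi, \emph{A uniformly convex hereditarily indecomposable Banach
space}, Israel J. Math. \textbf{102} (1997), 199--225.

\bibitem{fsz17}
D.~Freeman, Th.~Schlumprecht and A.~Zs\'ak, \emph{Closed ideals of
operators between the classical sequence spaces}, Bull. London Math.
Soc. \textbf{49} (2017), 859--876; arXiv:1612.01153.

\bibitem{fsz21}
D.~Freeman, Th.~Schlumprecht and A.~Zs\'ak, \emph{Banach spaces for
which the space of operators has $2^{\fc}$ closed ideals}, Forum Math.
Sigma \textbf{9} (2021), e27.

\bibitem{gmf}
I.~C. Gohberg, A.~S. Markus and I.~A. Fel'dman, \emph{Normally solvable
operators and ideals associated with them}, Amer. Math. Soc. Transl.
\textbf{61} (1967), 63--84; Russian original 1960.

\bibitem{gowers}
W.~T. Gowers, \emph{A solution to Banach's hyperplane problem}, Bull.
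London Math. Soc. \textbf{26} (1994), 523--530.

\bibitem{gm97}
W.~T. Gowers and B.~Maurey, \emph{Banach spaces with small spaces of
operators}, Math. Ann. \textbf{307} (1997), 543--568.

\bibitem{js}
W.~B. Johnson and G.~Schechtman, \emph{The number of closed ideals in
$L(L_p)$}, Acta Math. \textbf{227} (2021), 103--113.

\bibitem{llr}
N.~J. Laustsen, R.~J. Loy and C.~J. Read, \emph{The lattice of closed
ideals in the Banach algebra of operators on certain Banach spaces},
J. Funct. Anal. \textbf{214} (2004), 106--131.

\bibitem{lsz}
N.~J. Laustsen, Th.~Schlumprecht and A.~Zs\'ak, \emph{The lattice of
closed ideals in the Banach algebra of operators on a certain dual
Banach space}, J. Operator Theory \textbf{56} (2006), 391--402.

\bibitem{lt}
J.~Lindenstrauss and L.~Tzafriri, \emph{Classical Banach spaces II},
Springer, Berlin, 1979.

\bibitem{ls}
R.~Liu and J.~Shen, \emph{Duals of separable Banach spaces as Calkin
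algebras and universal ideal quotients}, arXiv:2609.32334 (2026).

\bibitem{loz}
G.~Ya. Lozanovskii, \emph{On some Banach lattices}, Siberian Math. J.
\textbf{10} (1969), 419--431.

\bibitem{mank}
P.~Mankiewicz, \emph{A superreflexive Banach space $X$ with $L(X)$
admitting a homomorphism onto the Banach algebra $C(\beta\bn)$}, Israel
J. Math. \textbf{65} (1989), 1--16.

\bibitem{mr}
B.~Maurey and H.~P. Rosenthal, \emph{Normalized weakly null sequence
with no unconditional subsequence}, Studia Math. \textbf{61} (1977),
77--98.

\bibitem{motakis}
P.~Motakis, \emph{Separable spaces of continuous functions as Calkin
algebras}, J. Amer. Math. Soc. \textbf{37} (2024), 1--37.

\bibitem{mpb}
P.~Motakis and A.~Pelczar-Barwacz, \emph{Reflexive Calkin algebras},
J. Eur. Math. Soc., published online 2025; arXiv:2401.18037.

\bibitem{os}
E.~Odell and Th.~Schlumprecht, \emph{On the richness of the set of $p$'s
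in Krivine's theorem}, Geometric aspects of functional analysis, Oper.
Theory Adv. Appl. \textbf{77}, Birkh\"auser, Basel, 1995, 177--198.

\bibitem{sz}
Th.~Schlumprecht and A.~Zs\'ak, \emph{The algebra of bounded linear
operators on $\ell_p\oplus\ell_q$ has infinitely many closed ideals},
J. Reine Angew. Math. \textbf{735} (2018), 225--247.

\bibitem{tz}
L.~Tzafriri, \emph{On the type and cotype of Banach spaces}, Israel
J. Math. \textbf{32} (1979), 32--38.

\end{thebibliography}

\end{document}
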